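# p-adic sums of multiple series and a complete form of the double shuffle relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Furusho and Jafari proved the regularized double shuffle relations for p-adic multiple zeta values. We extend their theorem from nested sums to all sums over rational polyhedra of rational functions with linear denominators, and to all linear cutoffs. The key estimate bounds the p-adic pole order of such a sum by its archimedean growth. We then prove that the enlarged system of relations is complete: it yields exactly the motivic relations among multiple zeta values.

## 1. Results

### 1.1. Previous work

Write $\zeta(k_1,\dots,k_d)=\sum_{0<n_1<\dots<n_d}n_1^{-k_1}\cdots n_d^{-k_d}$ for a multiple zeta value (MZV). Furusho [Fu1] defined p-adic MZVs $\zeta_p(\mathbf k)$ by Coleman integration. Besser and Furusho [BF] proved the double shuffle relations for them.

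Furusho and Jafari [FJ, Theorem 0.1] constructed a series regularization. They showed that it is independent of the branch of the logarithm, equals $\zeta_p$ on admissible indices, and satisfies the generalized double shuffle relations.

Later work treats nested sums at roots of unity [Y, J] and with admissible integer indices [Fa]. The p-adic MZVs also satisfy the associator relations [U], which imply the double shuffle relations [Fu3], and all motivic relations [Y].

The Deligne–Drinfeld conjecture was proved in 2026 [O, W, H]. Hence the associator relations generate all motivic relations. Whether the generalized double shuffle relations do so [IKZ] is, to my knowledge, still open.

The double shuffle relations arise from three operations on series: cutting the domain, partial fractions, and changing the cutoff. We justify these operations p-adically for a much larger class of series, and determine exactly which MZV relations they then give.

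### 1.2. p-adic sums

A **linear sum** is a pair $(P,R)$ as follows.

- $P\subset\mathbb Z^n$ is defined by finitely many rational affine inequalities.
- $R=Q/(L_1\cdots L_w)$, where $Q\in\mathbb Q[m_1,\dots,m_n]$ and the $L_j$ are rational affine forms with no zero on $P$.

Examples include MZV series with arbitrary integer indices, Mordell–Tornheim, Witten, Schur and conical zeta series, and their rational Hurwitz shifts. Using the real absolute value, put
$$\|R\|_\rho=\sum_{m\in P,\ |m|\le\rho}|R(m)|.$$

A **cutoff** is a rational affine form $c$ with $c(m)\ge\kappa|m|-\kappa'$ on $P$, for some constants $\kappa>0$ and $\kappa'$. For a character $\chi$ of $\mathbb Z^n$, consider the Puiseux series
$$f(t)=\sum_{m\in P}\chi(m)R(m)\,t^{c(m)}.$$
Throughout, $O(s^e)$ denotes an element of $s^eK[[s]][\log s]$, where $K$ is the coefficient ring in use.

**Theorem A.** Fix a prime $p$, a branch of the p-adic logarithm, and any character $\chi:\mathbb Z^n\to\mathbb C_p^\times$.

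1. For some $N$, the series $f(u^N)$ continues to a Coleman function on the complement of a finite subset of $\mathbb P^1$. Its expansion at $u=e^{-s/N}$ is an element $\hat f\in\mathbb C_p((s))[\log s]$ independent of $N$. The map $f\mapsto\hat f$ is linear and multiplicative.
2. If $\|R\|_\rho=o(\rho^d)$ for an integer $d\ge1$, then $\hat f=O(s^{1-d})$.
3. If $\sum_P|R|<\infty$, then $\hat f=Z_p(P,R,\chi)+O(s)$, and the constant $Z_p(P,R,\chi)$ is independent of the cutoff. For an MZV series it equals $\zeta_p(\mathbf k)$.
4. For fixed $(P,R,c)$ and $\chi=1$, the expansion $\hat f$ is independent of the branch for all but finitely many $p$.

Exceptional primes do occur. The sum $\sum_{m\ge1}1/(2m(2m-1))$ has value $\log2$, which depends on the branch when $p=2$.

### 1.3. Completeness

Consider symbols $[P,R,c]$, where $c$ is a cutoff with values in $\mathbb Z_{\ge0}$ on $P$. Let $\mathcal S$ be their $\mathbb Q$-span modulo two rules.

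**(a)** Symbols are additive under finite partitions of $P$. They are linear in $R$, regarded as a function on $P$.

**(b)** Symbols are invariant under affine changes of variables that restrict to bijections $P\to P'$.

The product $[P\times P',RR',c+c']$ makes $\mathcal S$ a ring. Let $\mathcal S^0$ be the subring spanned by symbols with $\|R\|_\rho=O(\rho^\varepsilon)$ for every $\varepsilon>0$. Let $\mathcal Z$ be the quotient ring of $\mathcal S^0$ by one more rule.

**(c)** $[P,R,c]=[P,R,c']$ whenever $\sum_P|R|<\infty$.

By Theorem A, the coefficient of $s^0$ defines a ring homomorphism
$$Z_p:\mathcal Z\to\mathbb C_p[T],\qquad T=\log s.$$

For positive integers $k_i,c_i$, let $\zeta(\mathbf k;\mathbf c)\in\mathcal Z$ be the class of
$$\sum_{m_1,\dots,m_d>0}\frac{t^{c_1m_1+\dots+c_dm_d}}{n_1^{k_1}\cdots n_d^{k_d}},\qquad n_i=m_1+\dots+m_i.$$
If $k_d\ge2$, this is independent of $\mathbf c$, and we call it an **MZV class**. The empty index gives $1$.

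**Theorem B.** The span of the MZV classes in $\mathcal Z$ is isomorphic to the algebra $\mathcal H$ of motivic MZVs. Thus a rational linear relation among MZVs follows from (a), (b), (c) if and only if it is motivic.

Let $\zeta^{\rm sh}(\mathbf k)$ be the usual shuffle-regularized combination of MZV classes, with $\zeta^{\rm sh}(1)=0$.

**Theorem C.** If $\mathbf k$ ends in exactly $l$ ones, then for every $\mathbf c$,
$$\zeta(\mathbf k;\mathbf c)=\sum_{j=0}^{l}\zeta^{\rm sh}(k_1,\dots,k_{d-j})\;\zeta(\{1\}^j;c_{d-j+1},\dots,c_d).$$
This holds in $\mathcal Z$, and hence p-adically.

The theorem of [FJ] follows from the two cases $\mathbf c=(1,\dots,1)$ and $\mathbf c=(d,\dots,2,1)$; see §6.2.

The main new results are Theorem A(2),(3) and Theorem B. Theorem B uses more series than the classical double shuffle relations do, so it does not settle the conjecture of [IKZ].

Over $\mathbb C$, Terasoma [T] reduced conical sums to iterated integrals, and Proposition 1 is a variant of that result. Rules (a) and (b) are modelled on the subdivision relations of Guo, Paycha and Zhang [GPZ].

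## 2. Reduction of linear sums

Take $r\in\{1,2\}$ cutoffs, and put
$$F=F[R]=\sum_{m\in P}\chi(m)R(m)\,t_1^{c_1(m)}\cdots t_r^{c_r(m)}.$$
This converges for small nonzero $t_i$, over $\mathbb C$ or $\mathbb C_p$, because $R$ grows at most polynomially in either absolute value.

We use lexicographic induction on $(n,w)$. For $n=0$ the series is a monomial. For $n\ge1$ there are two cases.

**Case I: the linear parts of the $L_j$ span the dual space.** Write $c_i+\gamma_i=\sum_j\alpha_{ij}L_j$ with rational constants. Then
$$(t_i\partial_{t_i}+\gamma_i)F=\sum_j\alpha_{ij}F[L_jR].\tag{1}$$
Each sum on the right has $w-1$ denominators.

**Case II: they do not span.** After a change of basis, write $m=(m',j)$ with all denominators independent of $j$.

Split the $m'$ into cosets of a sufficiently divisible sublattice, and reparametrize each coset. The integer parts of the bounds on $j$ then become affine functions of $m'$. Split again according to which bounds are active. No fibre is a whole line, since a cutoff exists.

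After shifting $j$ and possibly changing its sign, each piece has the form
$$m'\in P',\quad j\ge0\qquad\text{or}\qquad m'\in P',\quad0\le j<\ell(m'),$$
with $\ell$ an integral affine form. The part where $\ell\le\deg Q$ is a finite union of slices $j=\text{const}$, which have dimension $n-1$. So assume $\ell>\deg Q$.

Write $R=\sum_kR_k(m')\binom jk$, and write the remaining factor as $\chi(m')t^{c'(m')}z^j$, up to a constant. Here $z=\xi t^b$, with $\xi$ constant and $b\in\mathbb Q^r$. Sum over $j$ using
$$\sum_{j\ge0}\binom jkz^j=\frac{z^k}{(1-z)^{k+1}},\tag{2}$$
$$\sum_{0\le j<\ell}\binom jkz^j=\frac{z^k}{(1-z)^{k+1}}\Bigl(1-z^\ell\sum_{i=0}^k\binom\ell i(z^{-1}-1)^i\Bigr).\tag{3}$$
If $z$ is identically $1$, the finite sum is $\binom\ell{k+1}$ instead.

In every case we obtain sums over $P'$. Their exponents $c'$ and $c'+b\ell$ are cutoffs, because up to constants they are the values of $c$ at the ends of the fibres.

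Let $X$ be the complement in $\mathbb G_m^r$ of finitely many hypersurfaces $\xi t^v=1$, with $v\in\mathbb Z^r\setminus0$. Write $\mathcal O(X)$ for its algebraic functions. Call a convergent Laurent series $F$ **unipotent on $X$** if there are convergent Laurent series $F_0=1,F_1,\dots,F_q$ such that

- the partial derivatives of $F_i$ lie in $\sum_{j<i}\mathcal O(X)F_j$;
- $F\in\sum_j\mathcal O(X)F_j$.

**Proposition 1.** For suitable $N$ and $X$, the series $F(t_1^N,\dots,t_r^N)$ is unipotent on $X$. If $\chi=1$, the construction is defined over $\mathbb Q$ and every $\xi$ equals $1$.

*Proof.* In Case I, equation (1) exhibits $t^\gamma F$ as a primitive of a form built from earlier series. In Case II, formulas (2) and (3) express $F$ through earlier series, with powers of binomials as denominators. Choose $N$ to clear all fractional exponents. ∎

## 3. Power counting

We isolate what the estimate needs, since it will be used twice. Take either $k=\mathbb C_p$ with arbitrary characters, or $k=\mathbb Q$ with $\chi=1$. Let $\mathcal L$ be the $k$-span of the one-variable series $f$, and let $K$ be a commutative $k$-algebra.

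An **expansion theory** is a $k$-algebra homomorphism $\mathcal L\to K((s))[\log s]$, $f\mapsto\hat f$, with two properties.

**(E1)** It sends $t^\gamma$ to $e^{-\gamma s}$ and intertwines $t\partial_t$ with $-\partial_s$. Replacing $f(t)$ by $f(t^N)$ replaces $(s,\log s)$ by $(Ns,\log s+\kappa_N)$, for a constant $\kappa_N\in K$.

**(E2)** Let $c$ and $c+h$ be cutoffs. For rational $\theta\in[0,1]$ put
$$f_\theta^{(i)}=\sum_P\chi\,h^iR\,t^{c+\theta h}.$$
If $\hat f_\theta^{(i)}=O(s^e)$ for all such $\theta$, then
$$\hat f_0^{(0)}=\sum_{j<i}\frac{s^j}{j!}\hat f_1^{(j)}+O(s^{e+i}).$$

Property (E2) is Taylor's formula in the cutoff.

**Theorem 2.** In any expansion theory:

1. if $\|R\|_\rho=o(\rho^d)$ with $d\ge1$ an integer, then $\hat f=O(s^{1-d})$;
2. if $\sum_P|R|<\infty$, then $\hat f$ is a constant plus $O(s)$, and the constant is independent of the cutoff.

*Proof.* (1) Follow the induction of §2, and put $e=1-d\le0$. The case $n=0$ is clear.

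In Case I, $\|L_jR\|_\rho=o(\rho^{d+1})$. By (1) and induction, $\partial_s(e^{-\gamma s}\hat f)=O(s^{-d})$. Integrating gives $\hat f=O(s^e)$.

In Case II, the growth hypothesis passes to each piece.

Consider first an infinite fibre. Equivalence of norms on polynomials of bounded degree gives
$$\sum_{0\le j<\ell}\Bigl|\sum_ka_k\binom jk\Bigr|\ \ge\ C\sum_k|a_k|\,\ell^{k+1}\qquad(\ell>\deg Q),\tag{4}$$
with $C>0$ independent of $\ell$. Uniformity for large $\ell$ follows by rescaling $j=\ell x$ and comparing with the integral over $[0,1]$.

Taking $\ell$ comparable to $\rho$ gives $\|R_k\|_\rho=o(\rho^{d-k-1})$. So either $R_k=0$ on $P'$, or $d-k-1\ge1$. In the latter case the sum over $P'$ is $O(s^{e+k+1})$ by induction. The factor (2) has a pole of order at most $k+1$, which gives the required bound.

Now consider a finite fibre. Inequality (4) gives $\|\ell^{k+1}R_k\|_\rho=o(\rho^d)$. Since $\ell\ge1$, induction gives:

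(∗) For $0\le i\le k+1$, the sum of $\ell^iR_k$ over $P'$ has expansion $O(s^e)$, for every cutoff and every allowed character.

This settles the case $z=1$. It also settles $\xi\ne1$, since $1-z$ is then invertible at $s=0$.

There remains $z=t^b$ with $b\ne0$. For a polynomial $q$, let $g_\theta[q(\ell)]$ be the expansion of
$$\sum_{P'}\chi\,q(\ell)R_k\,t^{c'+\theta b\ell}.$$
By (3), it suffices to prove
$$g_0[1]-\sum_{i\le k}(e^{bs}-1)^i\,g_1\!\left[\tbinom\ell i\right]=O(s^{e+k+1}).\tag{5}$$
Property (E2), with $h=b\ell$, and (∗) give
$$g_0[1]=\sum_{i\le k}\frac{(bs)^i}{i!}\,g_1[\ell^i]+O(s^{e+k+1}).$$
Both $\sum_{i\le k}(e^{bs}-1)^i\binom\ell i$ and $\sum_{i\le k}(bs\ell)^i/i!$ are polynomials in $\ell$ of degree at most $k$. Both are congruent to $e^{bs\ell}$ modulo $s^{k+1}$. A second use of (∗) proves (5).

(2) Absolute convergence implies $\|hR\|_\rho=o(\rho)$ for every affine form $h$. Taking $h=c$ gives $\partial_s\hat f=O(1)$, so $\hat f$ is a constant plus $O(s)$. Taking $h=c'-c$ in (E2), with $i=1$ and $e=0$, gives independence of the cutoff. ∎

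### A reduction for checking (E2)

Put $F^{(i)}=\sum_P\chi\,h^iR\,t_1^ct_2^{c+h}$ and $F=F^{(0)}$. Then $f^{(i)}_\theta=F^{(i)}(t^{1-\theta},t^\theta)$.

By Proposition 1 and (E1), we may rescale the cutoffs so that $F$ is unipotent on some $X$. So is each $F^{(i)}=(t_2\partial_{t_2}-t_1\partial_{t_1})^iF$.

Subdivide $[0,1]$ at the zeros of the functions $v(\theta)=v_1(1-\theta)+v_2\theta$, where $\xi t^v=1$ runs over the removed curves. It suffices to prove (E2) on each subinterval, for all the summands $h^jR$, because the resulting Taylor formulas compose.

On one subinterval, use its endpoints as the two cutoffs, and rescale again. Each $v(\theta)$ has constant sign in its interior. We may therefore assume
$$X=\mathbb G_m^2\setminus\bigcup\{\xi t^v=1\},\qquad\text{with every }v\in\mathbb Z_{\ge0}^2\setminus0.\tag{6}$$
We also remove the lines $t_1=1$ and $t_2=1$.

Near $(1,1)$ use the coordinates
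$$t_1=e^{-s(1-\theta)},\qquad t_2=e^{-s\theta},\qquad\text{in which}\qquad\partial_\theta^iF=(-s)^iF^{(i)}.\tag{7}$$
The function $1-\xi t^v$ is a unit if $\xi\ne1$, and is $s\,v(\theta)$ times a unit otherwise. Let $\Sigma\subset\mathbb Q$ be the finite set of zeros of the $v(\theta)$. It contains $0$ and $1$ and does not meet $(0,1)$.

## 4. The p-adic expansion theory

We use Berkovich's extension of Coleman integration [Be, Theorems 1.6.1, 1.6.2 and §9.1], which needs no hypothesis of good reduction.

For a fixed branch of the logarithm, it assigns to each smooth $\mathbb C_p$-analytic space $Y$ a differential algebra $S(Y)$ of locally analytic functions. These algebras have the following properties.

- $S(Y)$ contains the analytic functions, $\log\in S(\mathbb G_m)$, and $S$ is stable under analytic pullback.
- If $Y$ is connected, a section with zero differential is constant, and a section vanishing on a nonempty open set is zero.
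- If $Y$ is simply connected, every closed one-form with coefficients in $S(Y)$ has a primitive in $S(Y)$.
- On curves with good reduction, the iterated primitives are Coleman's.

Connected open subsets of the Berkovich line are simply connected. So is the complement of a hypersurface in an affine space or an open polydisc. Indeed, the standard contraction through expanding polydiscs never decreases the absolute value of a function, so it preserves that complement.

Taking primitives successively, we see that a series unipotent on $X$ extends uniquely to a section of $S(X^{\rm an})$. At each step the form is closed, because it is closed on the region of convergence.

**Lemma 3.** Let $F$ be unipotent on $X$. Let $D$ be an open disc with coordinate $w$, and $Y$ a connected open subset of the line with coordinate $y$. Suppose an analytic map $D^*\times Y\to X$ pulls $\mathcal O(X)$ back into $\mathcal O(D\times Y)[1/w]$.

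Then $F$ lies in the ring generated by $\mathcal O(D\times Y)[1/w]$, $\log w$ and $S(Y)$. In particular,
$$F=\sum_{j,k}F_{jk}(y)\,w^j\log^kw,\qquad F_{jk}\in S(Y).$$

If $Y=D'^*$ is a punctured disc and $\mathcal O(X)$ pulls back into $\mathcal O(D\times D')[1/wy]$, then $F\in\mathcal O(D\times D')[1/wy,\log w,\log y]$. The corresponding statement holds in one variable.

*Proof.* It suffices to show that each of these rings contains $G$ whenever it contains the partial derivatives of $G$.

Termwise integration in $w$ gives an element $G_1$ of the ring with $\partial_wG_1=\partial_wG$. Then $\partial_y(G-G_1)$ lies in the ring and is independent of $w$. So it lies in $S(Y)$, or in $\mathcal O(D')[1/y,\log y]$ in the second case, and has a primitive there. What remains of $G$ is constant. ∎

The one-variable case defines $\hat f$. Uniqueness of continuation and functoriality give Theorem A(1) and (E1).

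**Proof of (E2).** Assume (6), and let $Y=\{|\theta|<p\}\setminus\Sigma$. For small $s$, Lemma 3 applied to (7) gives
$$F^{(i)}=\sum_{j,k}F^{(i)}_{jk}(\theta)\,s^j\log^ks,\qquad F^{(i)}_{jk}\in S(Y).\tag{8}$$

Take a rational $\theta=b/(a+b)\in(0,1)\cap\mathbb Z_p$. Pulling back along $u\mapsto(u^a,u^b)$ shows that (8) specializes to $\hat f^{(i)}_\theta$.

These $\theta$ are dense in $\mathbb Z_p$. The hypothesis of (E2), local analyticity and uniqueness therefore give $F^{(i)}_{jk}=0$ for $j<e$. By (7), each $F_{jk}$ with $j<e+i$ is a polynomial in $\theta$ of degree less than $i$.

Taylor's formula for these polynomials is (E2), provided (8) also specializes correctly at $\theta=0$ and $\theta=1$. We check this for $F$ at $\theta=0$. The other cases are identical.

Fix a point of the line $t_2=1$ lying on no other removed curve. Let $Y'$ be this line with small closed discs removed around $0$, $\infty$ and its intersections with those curves. Choose the discs so that $Y'$ contains the fixed point and meets the region of convergence.

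Lemma 3, with $w=1-t_2$ small, gives
$$F=\sum G_{jk}(t_1)\,w^j\log^kw,\qquad G_{jk}\in S(Y').$$
Since $c$ is a cutoff, the original series converges for $t_1$ small and $0<|t_2|<2$. In that region $G_{jk}=0$ for $j<0$ or $k>0$, and $G_{00}=f_0^{(0)}$.

By uniqueness, these identities continue over $Y'$. Thus $F$ extends analytically across the fixed point, and its value there is the continuation of $f^{(0)}_0$.

Finally, apply the second part of Lemma 3 at $s=\theta=0$. It gives
$$F=\sum a_{kl}(s,\theta)\log^ks\,\log^l\theta,$$
with $a_{kl}$ meromorphic. For every fixed small $s\ne0$, we have just shown that $F$ is analytic at $\theta=0$. Hence $a_{kl}=0$ for $l>0$, and $a_{k0}$ has no pole along $\theta=0$. So (8) extends to $\theta=0$ with value $\hat f_0^{(0)}$. ∎

**Proof of Theorem A.** Parts (2) and (3) follow from Theorem 2. For an MZV series, the cutoff $n_d$ gives $f=\mathrm{Li}_{\mathbf k}(t)$. Its constant term at $t=1$ is $\zeta_p(\mathbf k)$ by definition.

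For (4), Proposition 1 gives $N$ and $X=\mathbb G_m\setminus\mu_M$ independent of $p$. Integration by parts expresses $f(u^N)$ as a $\mathbb Q(\mu_M)(u)$-linear combination of iterated integrals on $X$ based at $0$.

For $p\nmid M$, expand these integrals in $1-u$ and $\log(1-u)$. The coefficients are combinations of p-adic multiple L-values, which are independent of the branch [Y]. Finally, $\log(1-u)$ equals $\log s-\log N$ plus a rational power series in $s$, and $\log N$ is independent of the branch when $p\nmid N$. ∎

## 5. The relations are motivic

We construct a second expansion theory, now with $\chi=1$.

### 5.1. Twisted continuation

Let $X$ be Zariski open in $\mathbb A^1_{\mathbb C}$ or $\mathbb A^2_{\mathbb C}$, with irreducible boundary equations $h_i$. Let $U_X$ be the complete graded algebra on degree-one generators $N_i$, with the relations expressing flatness of $d-\sum N_i\,d\log h_i$.

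Parallel transport identifies the completed complex span of the paths between two base points with $U_X$ [Ko, Ha]. The augmentation filtration and the degree filtration make the rational span a pro-mixed Tate Hodge structure. For tangential base points one uses regularized transport, setting the logarithms of the chosen local coordinates to zero.

Let $G$ be the Tannaka group of mixed Tate $\mathbb Q$-Hodge structures. It acts on these path spaces and preserves composition and group-like elements. Its action commutes with two kinds of maps:

- those induced by algebraic maps from a curve $Y$ to $X$;
- those obtained by pushing a punctured boundary curve $Y$ into $X$ along a normal coordinate.

Indeed, the connection induces a logarithmic connection on $Y$, after dropping the normal term in the second case. So a degree-preserving homomorphism $U_Y\to U_X$ intertwines the regularized transports. The map of path spaces is therefore a morphism of Hodge structures.

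A series unipotent on $X$ has moderate growth, and its branches span a finite-dimensional unipotent local system. Continuation along a path thus extends linearly to completed path spaces. Continuation along a group-like element respects products and derivatives. It also commutes with restriction to curves and with expansion along boundary curves.

For $f\in\mathcal L$ and $g\in G(\mathbb C)$, continue $f(u^N)$ along $g(\mathrm{dch})$. Here $\mathrm{dch}$ is the straight path from the tangent vector $du=1$ at $0$ to the tangent vector $ds=1$ at $u=1$, where $u=e^{-s/N}$. Expand the result in $s$.

Letting $g$ vary gives $\hat f$ with coefficients in the ring $K$ of complex functions on $G(\mathbb C)$. Equivariance shows that $\hat f$ is independent of $N$ and $X$. Property (E1) holds, since rescaling the tangent vector only shifts $\log s$ by a constant.

### 5.2. Proof of (E2)

Assume (6). Then $X$ contains the open square $(0,1)^2$, and only the coordinate axes pass through the origin. Let $o$ be the standard tangential base point there.

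Blow up $(1,1)$. In the coordinates (7), put $E=\{s=0\}\setminus\Sigma$. For $\theta\in[0,1]$, let $b_\theta$ be the tangential base point over $\theta$. At the endpoints use the coordinates $(s,\theta)$ and $(s,1-\theta)$.

Let $\gamma_\theta$ be the path from $o$ to $b_\theta$ through the square. It is $\gamma_{1/2}$ followed by the straight path $\delta_\theta$ in $E$.

**Step 1.** *For rational $\theta\in[0,1]$, continuing $F^{(i)}$ along $g(\gamma_\theta)$ and specializing at $\theta$ gives $\hat f^{(i)}_\theta(g)$.*

For interior $\theta$, use equivariance for the curve $u\mapsto(u^a,u^b)$.

For $\theta=0$, follow first the side $t_1=0$ and then the side $t_2=1$. The coefficients of $F^{(i)}$ in $t_1$ are Laurent polynomials in $t_2$, so twisted continuation along the first side changes nothing. Along the second side, each Taylor coefficient in $1-t_2$ is continued by $g(\mathrm{dch})$. This proves the claim at $0$, and the case $\theta=1$ is symmetric.

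**Step 2.** Fix $g_0$. Continue $F^{(i)}$ along $g_0(\gamma_{1/2})$, and let $\varphi(\theta)$ be the coefficient of $s^j\log^ks$, for some $j<e$. *We claim that $\varphi=0$.*

Let $V$ be the sum of sufficiently deep finite-dimensional truncations of the path spaces $\pi(X;o,b_{1/2})$ and $\pi_1(E,1/2)$. Let $G'$ be the kernel of the action of $G$ on $V$.

Since $G'$ fixes the truncated $\pi_1(E,1/2)$, its action on the truncated torsor of paths from $1/2$ to $\theta$ is given by a homomorphism to that unipotent group. On the abelianization, this homomorphism is given by the Kummer extensions of the numbers
$$\frac{\theta-\sigma}{1/2-\sigma},\qquad\sigma\in\Sigma.\tag{9}$$

The Kummer classes killed by $G'$ form a finite-dimensional subspace of $\mathbb C^\times\otimes\mathbb Q$, because $G/G'$ is an algebraic group. For infinitely many rational $\theta\in(0,1)$, the numbers (9) are independent modulo this subspace. To obtain such $\theta$, impose $\theta\equiv\sigma\pmod{q_\sigma}$ for distinct large primes $q_\sigma$.

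For these $\theta$ the homomorphism is onto the abelianization, hence onto. So $G'(\mathbb C)$ acts transitively on the truncated path torsor.

Now let $g$ range over $G'(\mathbb C)g_0$. The germ $\varphi$ stays the same, while $g(\delta_\theta)$ ranges over all truncated paths. By Step 1 and the hypothesis of (E2), every branch of $\varphi$ vanishes at these infinitely many $\theta$.

If $\varphi\ne0$, unipotence gives a nonzero single-valued function in the span of its branches. This function has moderate growth, so it is rational. It cannot have infinitely many zeros. Hence $\varphi=0$.

**Step 3.** By (7), the coefficients of $s^j\log^ks$ with $j<e+i$ in the continuation of $F$ are polynomials in $\theta$ of degree less than $i$. Continuation along $g_0(\delta_0)$ and $g_0(\delta_1)$ leaves polynomials unchanged. Taylor's formula and Step 1 give (E2). ∎

### 5.3. Consequences

**Proposition 4.** Every rational linear relation among MZV classes in $\mathcal Z$ is motivic.

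*Proof.* By Theorem 2, the coefficient of $s^0$ defines a ring homomorphism $\mathcal Z\to K$. It sends an MZV class to the function $g\mapsto\int_{g(\mathrm{dch})}\omega_{\mathbf k}$, where $\omega_{\mathbf k}$ is the usual word in differential forms. This is the matrix coefficient defining the motivic MZV, pulled back to $G$.

The Hodge realization of mixed Tate motives over $\mathbb Z$ is fully faithful, and its image is closed under subobjects [DG, Proposition 2.14]. So $G$ surjects onto the motivic Galois group. A relation between these functions on $G$ is therefore motivic. ∎

The same argument covers limits of finite sums. Write $\zeta_{\le N}(\mathbf k)$ for the MZV sum restricted to $n_d\le N$.

**Corollary 5.** Suppose that, for all $N\ge1$,
$$\sum_{\mathbf k}a_{\mathbf k}\,\zeta_{\le N}(\mathbf k)=\sum_\nu\ \sum_{m\in P_\nu,\ c_\nu(m)=N}R_\nu(m).$$
Here the $\mathbf k$ are nonempty and admissible, $a_{\mathbf k}\in\mathbb Q$, and there are finitely many linear sums $(P_\nu,R_\nu)$, with positive integral cutoffs $c_\nu$. Suppose also that $\sum_{c_\nu(m)=N}|R_\nu(m)|\to0$ for each $\nu$.

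Then the relation $\sum a_{\mathbf k}\zeta(\mathbf k)=0$ is motivic and holds p-adically.

*Proof.* Multiply by $t^N$ and sum over $N$. Since $\|R_\nu\|_\rho=o(\rho)$, Theorem 2 shows that $(1-t)^{-1}\sum a_{\mathbf k}\mathrm{Li}_{\mathbf k}(t)$ has expansion $O(1)$ in both theories. So the constant term of $\sum a_{\mathbf k}\mathrm{Li}_{\mathbf k}$ vanishes. ∎

## 6. Regularization and completeness

We now work with symbols and use only rules (a), (b), (c).

### 6.1. Proof of Theorem C

Define $\mathcal S_2$ like $\mathcal S$, using symbols $\sum_PR\,x^{c_1}y^{c_2}$. Here the $c_i$ take values in $\mathbb Z_{\ge0}$ and $c_1+c_2$ is a cutoff. Setting $x=y=t$ gives a ring homomorphism $\mathcal S_2\to\mathcal S$.

Multiplication of $R$ by $c_1$ and by $c_2$ defines commuting derivations $D_x,D_y$. Restriction to $c_1=0$ defines evaluation at $x=0$.

An element killed by both $D_x$ and evaluation at $x=0$ is zero, because on $c_1\ge1$ we can divide by $c_1$. The same holds for $y$. By (a) and (b), the geometric series inverts $1-u$ for each nonconstant monomial $u$.

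Take noncommuting letters $A,B_1,\dots,B_r$ and monomials $u_i=xy^{c_i-1}$. Define
$$H(A;B_1u_1,\dots,B_ru_r)=\sum_{d,\mathbf k,\mathbf i}(-1)^d\Bigl(\sum_{m_1,\dots,m_d>0}\prod_{j=1}^d\frac{u_{i_j}^{m_j}}{n_j^{k_j}}\Bigr)\,\mathrm{ad}_A^{k_d-1}\bigl(B_{i_d}\cdots\mathrm{ad}_A^{k_1-1}(B_{i_1})\cdots\bigr).$$
The derivation $D_x$ multiplies the summand by $n_d$. Hence, with coefficients in $\mathcal S_2$,
$$D_xH=[A,H]-\sum_i\frac{u_i}{1-u_i}B_iH,\qquad H|_{x=0}=1.\tag{10}$$

By induction on word length, an equation of this form has at most one solution with a given value at $x=0$. Comparing $\Delta H$ with $H\otimes H$ shows that $H$ is group-like.

Set $x=y=t$. All coefficients then lie in $\mathcal S^0$, so we may pass to $\mathcal Z$. Put $\tau=\zeta(1;1)$, so that $H(0;Bt)=e^{-\tau B}$. Define
$$\Phi(A,B)=e^{\tau B}H(A;Bt).$$
This series is group-like and has no linear terms. Its coefficients on admissible words are the MZV classes, with sign $(-1)^d$. So its coefficient on $A^{k_d-1}B\cdots A^{k_1-1}B$ is $(-1)^d\zeta^{\rm sh}(\mathbf k)$ for every $\mathbf k$.

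We claim that
$$H(A;B_1t^{c_1},\dots,B_rt^{c_r})=H(0;B_1t^{c_1},\dots,B_rt^{c_r})\;\Phi\Bigl(A,\sum_iB_i\Bigr).\tag{11}$$

Let $H$ be the left side, and put $\bar H=H(A;(\sum B_i)t)$. By rule (c), their terms with $k_d\ge2$ agree. Every term with $k_d=1$ begins with some $B_i$. Therefore the Lie series $\log(H\bar H^{-1})$ has no word beginning with $A$.

Such a Lie series does not involve $A$. Indeed, order the letters with $A$ smallest. The least word of a nonzero multihomogeneous Lie polynomial is Lyndon, so it begins with $A$ if it contains $A$.

Thus $H\bar H^{-1}$ equals its value at $A=0$, which proves (11). Taking the coefficient of $A^{k_d-1}B_d\cdots A^{k_1-1}B_1$ proves Theorem C. ∎

### 6.2. The theorem of Furusho and Jafari

Put $\zeta^I(\mathbf k)=\zeta(\mathbf k;1,\dots,1)$ and $\zeta^S(\mathbf k)=\zeta(\mathbf k;d,\dots,1)$. Their cutoffs are $n_d$ and $n_1+\dots+n_d$.

The first family satisfies the integral shuffle relations, because $H$ is group-like. The second satisfies the series shuffle relations, by (a) and (b). They agree on admissible indices by (c). Newton's identities and (c) give
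$$\sum_j\zeta^I(\{1\}^j)u^j=e^{\tau u},\qquad\sum_j\zeta^S(\{1\}^j)u^j=\exp\Bigl(\tau u-\sum_{n\ge2}\frac{\zeta(n)}n(-u)^n\Bigr).$$

Apply $Z_p$, which sends $\tau$ to $-T$. Theorem C becomes the regularization relation $\zeta_p^S=\mathbb L_p(\zeta_p^I)$, where
$$\mathbb L_p(e^{Tu})=\exp\Bigl(Tu-\sum_{n\ge2}\zeta_p(n)\frac{u^n}n\Bigr).$$

This expresses $\zeta_p^S$ through $T$ and p-adic MZVs, so it is independent of the branch by [Fu1]. It coincides with the regularization of [FJ], since the series shuffle relations, the admissible values and $\zeta_p^S(1)=-T$ determine both. This recovers all three parts of [FJ, Theorem 0.1].

### 6.3. Proof of Theorem B

We carry out the classical two factorizations of the KZ solution [Dr, OU] inside $\mathcal S_2$.

Let $\mathfrak t_4$ be the Lie algebra with generators $t_{ij}=t_{ji}$ and relations $[t_{ij},t_{kl}]=0$ and $[t_{ij},t_{ik}+t_{jk}]=0$, for distinct indices. Put $t_{123}=t_{12}+t_{13}+t_{23}$. On the completed enveloping algebra with coefficients in $\mathcal S_2$, consider
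$$\nabla_x=D_x-\mathrm{ad}\,t_{12}+\frac{x\,t_{23}}{1-x}+\frac{xy\,t_{24}}{1-xy},\qquad\nabla_y=D_y-\mathrm{ad}\,t_{123}+\frac{y\,t_{34}}{1-y}+\frac{xy\,t_{24}}{1-xy}.$$

These operators commute. This follows from $[t_{12},t_{123}]=0$ and the flatness of the KZ connection for the points $(0,xy,y,1)$. Flatness is an identity of rational functions, so it holds in $\mathcal S_2$.

Define
$$H_1=H(t_{12};t_{23}x,t_{24}xy)\,H(t_{123};t_{34}y),$$
$$H_2=H(t_{123};t_{34}y,t_{24}xy)\,H(t_{12};t_{23}x),$$
exchanging the roles of $x$ and $y$ where appropriate.

By (10) and the braid relations, $\nabla_xH_1=0$ and $\nabla_yH_2=0$. The element $\nabla_xH_2$ is killed by $\nabla_y$ and vanishes at $y=0$, so it is zero. Since $H_1$ and $H_2$ agree at $x=0$, we get $H_1=H_2$.

Set $x=y=t$, pass to $\mathcal Z$, and apply (11) to all four factors. The factors $e^{-\tau t_{34}}$ and $e^{-\tau t_{23}}$ commute with the $\Phi$ immediately to their left.

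Since $\log\Phi$ has no linear terms, a summand commuting with both arguments of $\Phi$ can be dropped. We obtain
$$\Phi(t_{12},t_{23}+t_{24})\,\Phi(t_{13}+t_{23},t_{34})=\Xi\;\Phi(t_{12}+t_{13},t_{24}+t_{34})\,\Phi(t_{12},t_{23}),$$
where $\Xi$ involves only $t_{23},t_{24},t_{34}$. Setting every $t_{1j}$ equal to $0$ gives $\Xi=\Phi(t_{23},t_{34})$. So $\Phi$ satisfies the pentagon equation over $\mathcal Z$.

Let $\mathcal P$ be the graded $\mathbb Q$-algebra representing group-like solutions of the pentagon equation without linear terms. Let $\mathcal Z_{\rm MZV}$ be the span of the MZV classes. The pentagon equation and Proposition 4 give surjections
$$\mathcal P\longrightarrow\mathcal Z_{\rm MZV}\longrightarrow\mathcal H,$$
whose composite preserves weight.

The indecomposables of $\mathcal P$ are dual to the Lie solutions of the linearized pentagon equation. In weight $2$ these have dimension at most one. In weights at least $3$ they form $\mathfrak{grt}_1$ [Fu2]. By the Deligne–Drinfeld theorem [O, W, H], $\mathfrak{grt}_1$ is free on one generator in each odd weight at least $3$.

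Hence the Hilbert series of $\mathcal P$ is bounded coefficientwise by
$$\frac1{1-q^2}\cdot\frac1{1-q^3-q^5-\cdots}=\frac1{1-q^2-q^3}.$$
By Brown's theorem [Br], this is the Hilbert series of $\mathcal H$. Both surjections are therefore isomorphisms. ∎

## References

[Be] V. Berkovich, *Integration of One-forms on P-adic Analytic Spaces*, Ann. of Math. Studies 162 (2007).

[BF] A. Besser, H. Furusho, The double shuffle relations for p-adic multiple zeta values, *Contemp. Math.* 416 (2006).

[Br] F. Brown, Mixed Tate motives over ℤ, *Ann. of Math.* 175 (2012).

[DG] P. Deligne, A. Goncharov, Groupes fondamentaux motiviques de Tate mixte, *Ann. Sci. ENS* 38 (2005).

[Dr] V. Drinfeld, On quasitriangular quasi-Hopf algebras and a group closely connected with Gal(ℚ̄/ℚ), *Leningrad Math. J.* 2 (1991).

[Fa] K.-Y. Fan, p-adic multiple zeta values of integer indices, arXiv:2603.22923.

[FJ] H. Furusho, A. Jafari, Regularization and generalized double shuffle relations for p-adic multiple zeta values, *Compos. Math.* 143 (2007).

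[Fu1] H. Furusho, p-adic multiple zeta values I, *Invent. Math.* 155 (2004).

[Fu2] H. Furusho, Pentagon and hexagon equations, *Ann. of Math.* 171 (2010).

[Fu3] H. Furusho, Double shuffle relation for associators, *Ann. of Math.* 174 (2011).

[GPZ] L. Guo, S. Paycha, B. Zhang, Conical zeta values and their double subdivision relations, *Adv. Math.* 252 (2014).

[H] M. Hirose, Confluence relations, Hoffman basis over ℤ₍₂₎, and the Deligne–Drinfeld conjecture, arXiv:2610.23719.

[Ha] R. Hain, The geometry of the mixed Hodge structure on the fundamental group, *Proc. Sympos. Pure Math.* 46 (1987).

[IKZ] K. Ihara, M. Kaneko, D. Zagier, Derivation and double shuffle relations for multiple zeta values, *Compos. Math.* 142 (2006).

[J] D. Jarossay, p-adic multiple zeta values at roots of unity and p-adic pro-unipotent harmonic actions, III-1 and IV-1, arXiv:1708.08009 and 1712.09976.

[Ko] T. Kohno, On the holonomy Lie algebra and the nilpotent completion of the fundamental group of the complement of hypersurfaces, *Nagoya Math. J.* 92 (1983).

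[O] OpenAI, The Deligne–Drinfeld conjecture, preprint, September 2026.

[OU] S. Oi, K. Ueno, KZ equation on the moduli space M₀,₅ and the harmonic product of multiple polylogarithms, *Proc. London Math. Soc.* 105 (2012).

[T] T. Terasoma, Rational convex cones and cyclotomic multiple zeta values, arXiv:math/0410306.

[U] S. Ünver, Drinfel'd–Ihara relations for p-adic multi-zeta values, *J. Number Theory* 133 (2013).

[W] T. Willwacher, The Deligne–Drinfeld conjecture after OpenAI, arXiv:2610.15592.

[Y] G. Yamashita, Bounds for the dimensions of p-adic multiple L-value spaces, *Doc. Math.*, Extra Volume Suslin (2010).
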